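# Neither contractivity nor positivity implies maximal regularity on $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weis proved that a bounded analytic semigroup of positive contractions on $L^p$ has maximal regularity. We show that, for every $p\in(1,\infty)\setminus\{2\}$, neither positivity nor contractivity can be omitted. We also show that on $L^p$ the angle of the $H^\infty$-calculus can exceed the angle of sectoriality, even for positive contraction semigroups. Finally, we show that the pointwise ergodic theorem fails for positive power-bounded operators on $L^p$, for every $1<p<\infty$.

## 1. Introduction

Let $-A$ generate a bounded analytic semigroup on a complex Banach space $X$. Then $A$ has *maximal regularity* if, for each $f\in L^2(\mathbb R_+;X)$, the solution of $u'+Au=f$, $u(0)=0$, satisfies $Au\in L^2(\mathbb R_+;X)$. We write $\omega(A)$, $\omega_R(A)$ and $\omega_{H^\infty}(A)$ for the angles of sectoriality, of $R$-sectoriality and of the bounded $H^\infty$-calculus. The words "positive" and "contractive" refer to real times $t\ge0$.

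### Previously known results

**Maximal regularity.** Lamberton [La] proved maximal regularity on $L^p$ for semigroups that are bounded analytic on $L^2$ and contractive on every $L^q$, $1\le q\le\infty$. Explicit constants for subclasses were obtained recently in [EGH]. Weis [W1, W2] proved it for bounded analytic semigroups that are positive and contractive on a single $L^p$.

Kalton and Lancien [KL] showed that analyticity alone does not suffice. Fackler [F2] gave positive counterexamples on the lattices $\ell^p(\ell^q)$, $p\ne q$. Whether contractivity alone, or positivity alone, suffices on $L^p$ is asked in [F1, Problems 3 and 4].

**Angles.** On Hilbert space, an operator with a bounded $H^\infty$-calculus satisfies $\omega_{H^\infty}(A)=\omega(A)$. The question for other spaces goes back to [CDMY]. Kalton [K] gave a counterexample on a uniformly convex space, and Kalton, Lorist and Weis [KLW] gave one on a closed subspace of $L^p$. Problem 1 of [F1] asks whether $\omega_R(A)=\omega(A)$ for $R$-sectorial operators on $L^p$ itself, possibly assuming positivity, contractivity, or both.

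**Ergodic averages.** Akcoglu [Ak] proved the dominated and pointwise ergodic theorems for positive contractions on $L^p$. They fail for power-bounded operators that are not positive; see [As]. Brunel [Br1] stated them for all positive operators with bounded Cesàro means. Sato found a flaw in the proof, and Lootgieter [Lo] refuted the amended statement of [Br2]. The examples of Sato and Lootgieter have unbounded Cesàro means, so they do not decide the original assertion.

To my knowledge, all these questions have remained open.

### New results

In Theorems A–C, let $1<p<\infty$ and $p\neq2$.

**Theorem A.** There is an invertible sectorial operator $A$ on $L^p[0,1]$ such that
$$\omega(A)=0,\qquad \|e^{-tA}\|\le e^{-t}\quad(t\ge0),\qquad \omega_R(A)=\omega_{H^\infty}(A)=\pi/2 .$$
Thus $-A$ generates a contraction semigroup that is bounded analytic of angle $\pi/2$, and $A$ fails maximal regularity, even on bounded time intervals.

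**Theorem B.**

1. For every $\sigma\in(0,\pi)$ there is an invertible sectorial operator $A$ on $L^p[0,1]$ with $\omega(A)=0$ and $\omega_R(A)=\omega_{H^\infty}(A)=\sigma$. If $\sigma\le\pi/2$, its semigroup can be chosen contractive.
2. There is a positive contraction semigroup $e^{-tA}$ on $L^p[0,1]$ with $0=\omega(A)<\omega_R(A)=\omega_{H^\infty}(A)\le\pi/2$.

**Theorem C.** Let $\varepsilon>0$. On $\ell^p$, and on $L^p[0,1]$, there is a positive semigroup with $\|e^{-tA}\|\le(1+\varepsilon)e^{-t}$ and $\omega(A)=0$ such that $A$ is not $R$-sectorial of any angle. In particular, $A$ has neither maximal regularity nor a bounded $H^\infty$-calculus.

**Theorem D.** Let $1<p<\infty$ and $\varepsilon>0$. There are a positive operator $W$ on $L^p[0,1]$ with $\sup_n\|W^n\|\le1+\varepsilon$ and a function $0\le f\in L^p[0,1]$ such that
$$\sup_{N\ge1}\frac1N\sum_{n=1}^N W^nf=\infty\quad\text{almost everywhere.}$$

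Problem 3 of [F1] also asks whether every contraction semigroup on $L^p$ has a bounded $H^\infty$-calculus of *some* angle, or bounded imaginary powers. We do not decide that part.

### The method

Theorems A and B come from an idea of Kriegler and Le Merdy [KLM]. If $u$ is a bounded representation of $\ell^\infty$, $p_m=u(e_m)$, and the operators $G_m$ commute with $u$, they show that finite sums satisfy
$$\Big\|\sum_m p_mG_m\Big\|\le\|u\|^2\,\mathcal R(\{G_m\}),$$
where $\mathcal R$ is the $R$-bound. They then use $R$-bounds to move representations from $L^p$ to $L^2$ after a change of density.

We turn this into an obstruction. Consider $A=\sum_m m!\,p_mG_m$. Its resolvent at one point involves essentially one $G_m$, so sectoriality depends only on $L^p$ norms. Its functional calculus involves all the $G_m$ at once, so it depends on $R$-bounds, and hence on $L^2$.

We take the $p_m$ to be martingale differences and let the $G_m$ act in independent variables. Then no change of density is needed, and Lemma 1 proves the required form of the principle directly. The main new ingredient is an $L^p$ contraction whose mean-zero part is quasinilpotent on $L^p$ but has the whole unit disc as its spectrum on $L^2$.

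Lacunary multipliers as counterexamples come from [BC, KL], and the mixing of $L^p$ and $L^2$ norms by independent copies from [R]. Theorems C and D use a separate triangular construction, in the spirit of McIntosh and Yagi [MY]. Theorem D also uses the logarithmic growth of the truncated Hilbert matrix, as in Menshov's divergent orthogonal series.

## 2. Conventions and quoted results

Put $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$ and $R(\lambda,A)=(\lambda-A)^{-1}$. A set of operators on $L^p$ is $R$-bounded if and only if
$$\Big\|\Big(\sum_j|T_jf_j|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p\tag{1}$$
for all finite choices of $T_j$ from the set and $f_j\in L^p$.

The angle $\omega(A)$, respectively $\omega_R(A)$, is the infimum of the $\theta$ for which $\{\lambda R(\lambda,A):\lambda\notin\overline{\Sigma_\theta}\}$ is bounded, respectively $R$-bounded. The angle $\omega_{H^\infty}(A)$ is the infimum of the $\theta>\omega(A)$ for which $\|F(A)\|\le C\sup_{\Sigma_\theta}|F|$ for all $F\in H_0^\infty(\Sigma_\theta)$. Here $H_0^\infty$ consists of the bounded holomorphic functions with power decay at $0$ and $\infty$.

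We use the following results on $L^p$, $1<p<\infty$.

* **(W)** For a bounded analytic semigroup, maximal regularity is equivalent to $\omega_R(A)<\pi/2$ [W1]. If the semigroup is exponentially stable, it is also equivalent to maximal regularity on a bounded interval [Do].
* **(KW)** If $A$ has a bounded $H^\infty$-calculus, then $A$ is $R$-sectorial and $\omega_R(A)=\omega_{H^\infty}(A)$ [KW].
* **(BR)** For $p\ge2$, martingale differences $d_m$ satisfy the Burkholder–Rosenthal equivalence [Bu]
$$\Big\|\sum d_m\Big\|_p\simeq_p\Big\|\Big(\sum E_{m-1}|d_m|^2\Big)^{1/2}\Big\|_p+\Big(\sum\|d_m\|_p^p\Big)^{1/p}.$$

## 3. Operators that detect two spectra

Let $(\Omega,\mu)$ be a nontrivial standard probability space with expectation $\mathbb E$, and let $L^q_0$ be the mean-zero subspace of $L^q(\Omega)$. For an operator $S$ on $L_0^q$, write $\|S\|_q$ and $\operatorname{sp}_q(S)$ for its norm and spectrum. When needed, we extend $S$ by zero on the constants. Let $\mathcal B$ be the algebra of operators that act boundedly and consistently on $L^p_0$ and $L^2_0$.

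Put $X=L^p(\Omega^{\mathbb N})$, which is lattice isometric to $L^p[0,1]$. Let $E_m$ be conditional expectation on the coordinates $\xi_1,\dots,\xi_m$, and let $\Delta_m=E_m-E_{m-1}$. Then $\Delta_mX=L^p(\Omega^{m-1};L^p_0)$. For $S\in B(L^p_0)$ define
$$[S]_m=(I\otimes S)\Delta_m,$$
where $S$ acts in the variable $\xi_m$. We have $\|[S]_m\|\le2\|S\|_p$, and $[S]_m$ commutes with the representation $a\mapsto\sum a_k\Delta_k$ of $\ell^\infty$.

**Lemma 1.**

(a) If $S_m\in\mathcal B$, then $\big\|\sum_{m=1}^n[S_m]_m\big\|\le C_p\max_m(\|S_m\|_p+\|S_m\|_2)$.

(b) Suppose that $S_m\to S$ in $B(L_0^p)$, and that an $R$-bounded sequence $(G_m)$ on $X$ satisfies $G_m\Delta_m=[S_m]_m$. Then $S\in\mathcal B$.

*Proof.* (a) Let $p\ge2$, $d_m=\Delta_mf$ and $d_m'=[S_m]_mf$. Both sequences are martingale differences, and
$$E_{m-1}|d'_m|^2\le\|S_m\|_2^2\,E_{m-1}|d_m|^2,\qquad\|d'_m\|_p\le\|S_m\|_p\|d_m\|_p .$$
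Apply (BR) to both. The case $p<2$ follows by duality, since $[S]_m^*=[S^*]_m$.

(b) Let $f$ be bounded with mean zero. Then $G_m$ maps $f(\xi_m)$ to $(S_mf)(\xi_m)$. Apply (1) for $m=k+1,\dots,k+n$, relabel the coordinates, and let $k\to\infty$. This gives
$$\Big\|\Big(\frac1n\sum_{j=1}^n|(Sf)(\xi_j)|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\frac1n\sum_{j=1}^n|f(\xi_j)|^2\Big)^{1/2}\Big\|_p .$$
Let $n\to\infty$ and use the strong law of large numbers, which also holds for nonnegative variables of infinite mean. Fatou's lemma on the left and bounded convergence on the right give $\|Sf\|_2\le C\|f\|_2$. Such $f$ are dense in $L_0^{\max(p,2)}$, so $S\in\mathcal B$. ∎

**Proposition 2.** Let $b_m,b\in\mathcal B$ satisfy $\|b_m-b\|_p\to0$. Assume that $\operatorname{sp}_p(b)$ and all $\operatorname{sp}_p(b_m)$ lie in $(0,\infty)$. Define $A$ on $X$ by
$$A^{-1}=E_0+\sum_{m\ge1}\frac1{m!}\,[b_m^{-1}]_m .$$

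(i) $A$ is sectorial and $\omega(A)=0$.

(ii) If $A$ is $R$-sectorial, then $|\arg z|\le\omega_R(A)$ for all $z\in\operatorname{sp}_2(b)\setminus\{0\}$.

(iii) Let $0<\theta<\pi$. Suppose that $\operatorname{sp}_2(b_m)\subset\Sigma_\theta$ and $\|F(b_m)\|_2\le\sup_{\Sigma_\theta}|F|$ for all $m$ and all $F\in H^\infty(\Sigma_\theta)$. Then $\omega_{H^\infty}(A)\le\theta$.

*Proof.* The set $\{b,b_1,b_2,\dots\}$ is a compact set of invertible operators on $L_0^p$. Hence $\|b_m^{\pm1}\|_p\le M$ for some $M$. The series defining $A^{-1}$ therefore converges in norm, and its sum is injective with dense range.

(i) Fix $\theta\in(0,\pi)$. For $z\notin\overline{\Sigma_\theta}$ and all $m$,
$$\big\|zR(z,b_m)-\mathbf 1_{\{|z|\ge1\}}I\big\|_p\le C_\theta\min(|z|,|z|^{-1}).\tag{2}$$
This follows from Neumann series when $|z|\le1/(2M)$ or $|z|\ge2M$, and from compactness in between.

For $\lambda\notin\overline{\Sigma_\theta}$, put $z_m=\lambda/m!$ and
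$$G(\lambda)=\frac{\lambda}{\lambda-1}E_0+\sum_{m\ge1}[z_mR(z_m,b_m)]_m .$$
We have $\sum_m\min(|z_m|,|z_m|^{-1})\le4$. By (2), the series converges in norm and differs by at most $8C_\theta$ from $\sum_{m\ge1,\ m!\le|\lambda|}\Delta_m$, which has norm at most $2$. Checking on the constants and on each $\Delta_mX$ shows that $G(\lambda)=\lambda R(\lambda,A)$.

(ii) Suppose $|\arg z|>\omega_R(A)$. The sequence $G(m!z)$ is $R$-bounded, and $G(m!z)\Delta_m=[zR(z,b_m)]_m$. By Lemma 1(b), the $L^p$-resolvent $R(z,b)$ belongs to $\mathcal B$. By density, its $L^2$ version inverts $z-b$ on $L^2_0$.

(iii) For $F\in H_0^\infty(\Sigma_\theta)$, the resolvent formula gives
$$F(A)E_n=F(1)E_0+\sum_{m=1}^n[F(m!\,b_m)]_m .$$
Integrating over a fixed contour in $\Sigma_\theta$ around $[1/M,M]$ gives $\|F(m!\,b_m)\|_p\le C\sup|F|$. By hypothesis, $\|F(m!\,b_m)\|_2\le\sup|F|$.

These two versions of $F(m!\,b_m)$ are consistent. Indeed, we may use a contour surrounding both spectra, and the resolvents are consistent on it because one of $L_0^p$, $L_0^2$ contains the other. Now apply Lemma 1(a) and let $n\to\infty$. ∎

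The next choice of $b_m$ preserves contractivity exactly.

**Proposition 3.** Let $N\in\mathcal B$. Suppose that $T=\mathbb E+N$ is a contraction on $L^p(\Omega)$, that $\operatorname{sp}_p(N)\subset[-1,1)$, and that $\|N\|_2\le1$. Let $A$ be the operator of Proposition 2 for
$$b_m=I-(1-\tfrac1m)N,\qquad b=I-N .$$
Then $\omega(A)=0$ and $\|e^{-tA}\|\le e^{-t}$. The semigroup is positive if $T$ is positive. Moreover,
$$\sup_{w\in\operatorname{sp}_2(N)\setminus\{1\}}|\arg(1-w)|\le\omega_R(A)=\omega_{H^\infty}(A)\le\arcsin\|N\|_2 .\tag{3}$$

*Proof.* Let $\arcsin\|N\|_2<\theta<\pi$. The map $w\mapsto1-(1-\frac1m)w$ sends the disc $|w|\le\|N\|_2$ into $\Sigma_\theta$. Von Neumann's inequality therefore verifies the hypothesis of Proposition 2(iii). Proposition 2 and (KW) now give $\omega(A)=0$ and (3).

Put
$$T_k=(I\otimes T)E_k=E_{k-1}+[N]_k,\qquad\lambda_k=k!-(k-1)!\ge0,$$
where $T$ acts in $\xi_k$. Each $T_k$ is a contraction on $X$, and it is positive if $T$ is. We claim that
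$$A=I+\sum_{k=1}^n\lambda_k(I-T_k)\quad\text{on }E_nX .$$
Both sides fix the constants. On $\Delta_mX$, $1\le m\le n$, the operator $T_k$ equals $0$ for $k<m$, equals $I\otimes N$ for $k=m$, and equals $I$ for $k>m$. So the right side acts there as $m!\,I-\lambda_mN=m!\,b_m$. This proves the claim.

On $E_nX$ we thus have
$$e^{-tA}=e^{-t}\,e^{-t\sum_{k\le n}\lambda_k}\exp\Big(t\sum_{k\le n}\lambda_kT_k\Big).$$
This operator has norm at most $e^{-t}$, and it is positive if $T$ is. Let $n\to\infty$. ∎

## 4. The contraction: proofs of Theorems A and B(1)

**Proposition 4.** Let $\Omega=[0,1]$ and $p\ne2$. There is $N\in\mathcal B$ such that $\mathbb E+N$ is a contraction on complex $L^p[0,1]$ and
$$\operatorname{sp}_p(N)=\{0\},\qquad\|N\|_2=1,\qquad\operatorname{sp}_2(N)=\{|w|\le1\}.$$

By taking adjoints, it suffices to treat $1<p<2$. Write $\langle g,h\rangle=\int gh$, and define
$$\Phi(w)=|1+w|^p-1-p\operatorname{Re}w,\qquad Q(x+iy)=\tfrac p2\big((p-1)x^2+y^2\big).$$
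Strict convexity gives $\Phi(w)>0$ for $w\neq0$. Taylor's formula gives $\Phi/Q\to1$ at $0$, and clearly $\Phi(w)/|w|^p\to1$ at infinity. Since $p<2$, there are constants $K$ and $K_r$, for each $r>0$, such that
$$\Phi(w)\le K\min(Q(w),|w|^p)\quad(w\in\mathbb C),\qquad|w|^p\le K_r\Phi(w)\quad(|w|\ge r).\tag{4}$$
Also $\Phi/Q\to0$ at infinity.

**Lemma 5.** Let $J,J'\subset[0,1]$ be intervals of positive length. Let $h$ be a bounded real function supported in $J$ with $\|h\|_2=1$. Let $0<\rho<1$ and $\eta>0$. Then there is a real simple function $h'$ supported in $J'$, with $\int h'=0$, $\|h'\|_2=1$ and $\|h'\|_p\le\eta$, such that
$$\int\Phi\big(\rho\langle g,h\rangle h'\big)\le\int_J\Phi(g)\qquad\text{for all }g\in L^p .\tag{5}$$

*Proof.* **Step 1: bounding the coefficient.** Put $z=\langle g,h\rangle$ and $D=\int_J\Phi(g)$. Choose $r>0$ such that $Q(w)\le\rho^{-1/2}\Phi(w)$ for $|w|\le r$. Split $g=g_1+g_2$, where $g_1=g\mathbf 1_{\{|g|\le r\}}$.

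Since $h$ is real, the Cauchy–Schwarz inequality applied to real and imaginary parts gives
$$Q(\langle g_1,h\rangle)\le\int_JQ(g_1)\le\rho^{-1/2}D .$$
Hölder's inequality and (4) give $|\langle g_2,h\rangle|\le\|h\|_{p'}(K_rD)^{1/p}$. As $\sqrt Q$ is a norm on $\mathbb R^2$, we obtain
$$Q(z)^{1/2}\le\rho^{-1/4}D^{1/2}+L_0D^{1/p},$$
with $L_0$ independent of $g$. Because $1/p>1/2$, there are $\delta,L>0$, independent of $g$, such that
$$Q(z)\le\rho^{-1}D\ \text{ if }D\le\delta,\qquad|z|^p\le LD\ \text{ if }D>\delta .\tag{6}$$

**Step 2: spreading $h'$ over many scales.** Choose $0<a_1<a_2$ such that $\Phi(w)\le\rho^{-1/2}Q(w)$ whenever $|w|\notin[a_1,a_2]$. Choose an integer $M$ with $\rho^{-1/2}+K/M\le\rho^{-1}$. For a large number $v$, put
$$v_l=v\,(2a_2/a_1)^l\qquad(1\le l\le M).$$
Let $h'$ take each of the values $\pm v_l$ on a subset of $J'$ of measure $1/(2Mv_l^2)$, and let it vanish elsewhere. The total measure needed is at most $v^{-2}$, so this is possible for large $v$.

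We have $\int h'=0$, $\|h'\|_2=1$ and $\|h'\|_p^p\le v^{p-2}$. Take $v$ so large that
$$\|h'\|_p\le\eta,\qquad KL\|h'\|_p^p\le1 .$$
For any $\zeta\in\mathbb C$, at most one of the numbers $|\zeta|v_l$ lies in $[a_1,a_2]$. Hence
$$\int\Phi(\zeta h')=\frac1M\sum_{l=1}^M\frac{\Phi(\zeta v_l)+\Phi(-\zeta v_l)}{2v_l^2}\le\Big(\rho^{-1/2}+\frac KM\Big)Q(\zeta)\le\rho^{-1}Q(\zeta).\tag{7}$$

**Step 3: conclusion.** If $D\le\delta$, then (7) and (6) give $\int\Phi(\rho zh')\le\rho Q(z)\le D$. If $D>\delta$, then (4) and (6) give $\int\Phi(\rho zh')\le K|z|^p\|h'\|_p^p\le D$. ∎

*Proof of Proposition 4.* Choose disjoint intervals $J_0,J_1,\dots$ and numbers $\rho_j\in(0,1)$ with $\prod_j\rho_j>0$. Let $h_0$ be a real simple function supported in $J_0$, with mean zero and $\|h_0\|_2=1$. Given $h_j$, apply Lemma 5 with $J=J_j$, $J'=J_{j+1}$ and $\rho=\rho_j$ to obtain $h_{j+1}$ with
$$\|h_j\|_{p'}\|h_{j+1}\|_p\le2^{-j}.$$
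Define
$$Ng=\sum_{j\ge0}\rho_j\langle g,h_j\rangle h_{j+1}.$$

*The operator on $L^2$.* The $h_j$ are orthonormal, so $\|N\|_2\le1$. For $|w|<1$, the vector $\sum_jw^j(\rho_0\cdots\rho_{j-1})^{-1}h_j$ is an eigenvector of $N^*$ with eigenvalue $w$. Thus $\operatorname{sp}_2(N)$ is the closed unit disc, and $\|N\|_2=1$.

*The operator on $L^p$.* The series defining $N$ converges in operator norm. Since $\|h_i\|_p\|h_i\|_{p'}\ge1$, for $n\ge1$ we have
$$\|N^n\|_p\le\sum_j\|h_j\|_{p'}\|h_{j+n}\|_p\le\sum_j\prod_{i=j}^{j+n-1}\|h_i\|_{p'}\|h_{i+1}\|_p\le2\cdot2^{-n(n-1)/2}.$$
So $\operatorname{sp}_p(N)=\{0\}$.

*Contractivity.* Let $f=1+g$ with $\int g=0$. Then $(\mathbb E+N)f=1+Ng$ and $\int Ng=0$. Disjointness of the supports, (5), and $\Phi\ge0$ give
$$\|1+Ng\|_p^p-1=\sum_j\int\Phi\big(\rho_j\langle g,h_j\rangle h_{j+1}\big)\le\sum_j\int_{J_j}\Phi(g)\le\int\Phi(g)=\|f\|_p^p-1 .$$
By homogeneity, $\|(\mathbb E+N)f\|_p\le\|f\|_p$ whenever $\int f\ne0$. Such $f$ are dense. ∎

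*Proof of Theorems A and B(1).* Let $N$ be given by Proposition 4, and let $0<\sigma\le\pi/2$. Put $s=\sin\sigma$. The operator
$$\mathbb E+sN=(1-s)\mathbb E+s(\mathbb E+N)$$
is a contraction on $L^p$. Apply Proposition 3 to $sN$. Both ends of (3) equal $\sigma$, which proves B(1) in this range. The case $\sigma=\pi/2$, together with (W), is Theorem A.

For $\pi/2<\sigma<\pi$, apply Proposition 2 with $b_m=b=e^{\sigma N}$. Here $\operatorname{sp}_p(b)=\{1\}$ and $e^{i\sigma}\in\operatorname{sp}_2(b)$. Von Neumann's inequality verifies the hypothesis of (iii) for every $\theta\in(\sigma,\pi)$. Parts (i)–(iii) and (KW) finish the proof. ∎

## 5. A Markov example: proof of Theorem B(2)

By Proposition 3, it suffices to find a measure-preserving Markov operator $T=\mathbb E+N$ such that $\operatorname{sp}_p(N)\subset(-1,1)$ and $\operatorname{sp}_2(N)\not\subset\mathbb R$. By taking adjoints we may assume $p>2$.

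Fix $r\in(0,1)$. Let $\Omega=\{0,1,2,\dots\}$ with $\mu_j=(1-r)r^j$, and put
$$\beta=\frac r{r^{2/p}+r^2},\qquad\alpha=\beta r^{2/p},\qquad\gamma=1-\alpha-\beta=\frac{(1-r)(r^{2/p}-r)}{r^{2/p}+r^2}>0 .$$
Define
$$(Pf)(j)=\alpha f(j+1)+\beta f(\max(j-1,0)),\qquad Tf=Pf+\gamma f(0)\mathbf 1 .$$
Then $T$ is a Markov operator. The identity $r=\alpha+\beta r^2$ gives stationarity of $\mu$ at each $j\ge1$. Stationarity at $0$ follows by conservation of mass. So $T$ is a positive contraction on every $L^q(\mu)$, and $T=\mathbb E+N$ with $N=T|_{L_0^q}$.

The operators $T$ and $P$ induce the same operator on $L^q/\mathbb C\mathbf 1\cong L_0^q$, and $P\mathbf 1=(1-\gamma)\mathbf 1$. Hence
$$\operatorname{sp}(P\text{ on }L^q)=\operatorname{sp}_q(N)\cup\{1-\gamma\}.$$
The norm of $P$ is at most $1$ on $L^1$ and equals $1-\gamma$ on $L^\infty$. By interpolation, it is less than $1$ on $L^p$.

Under the isometry $f\mapsto(\mu_j^{1/q}f(j))_j$ onto $\ell^q$, the operator $P$ becomes a tridiagonal matrix. Its superdiagonal entries are $\alpha r^{-1/q}$ and its subdiagonal entries are $\beta r^{1/q}$. Its only nonzero diagonal entry is $\beta$, in position $(0,0)$.

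For $q=p$ this matrix is real and symmetric, so its resolvent at any nonreal point exists on $\ell^2$. The inverse of a bounded invertible band matrix on $\ell^2$ has entries decaying exponentially away from the diagonal [DMS]. The resolvent is therefore bounded on $\ell^p$ too. Thus $\operatorname{sp}_p(N)\subset(-1,1)$.

For $q=2$ the matrix is a rank-one perturbation of a Toeplitz operator. Its essential spectrum is
$$\{\alpha r^{-1/2}\bar\zeta+\beta r^{1/2}\zeta:|\zeta|=1\}.$$
This set contains nonreal points because $\alpha\ne\beta r$. ∎

## 6. Positive semigroups: proof of Theorem C

### The construction

Let $1<p<\infty$. Let $Y$ be $\mathbb C$ or $\ell^p(\mathbb Z)$, and let $U_1,U_2,\dots$ be positive contractions on $Y$. On $Z=\ell^p(\mathbb Z;Y)$ define, for $k\in\mathbb Z$,
$$(C_kx)_i=\mathbf 1_{\{i>k\}}\sum_{j\le k}\frac{U_{i-j}x_j}{i-j}.$$
These operators are positive. The Hilbert matrix $(1/(a+b+1))_{a,b\ge0}$ has norm $H_p=\pi/\sin(\pi/p)$ on $\ell^p$, so $\|C_k\|\le H_p$.

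Fix $\eta\in(0,1)$. For $\operatorname{Re}z>0$, put $c_i(z)=e^{-2^iz}$ and
$$D_z=\operatorname{diag}(c_i(z)),\qquad K_z=\sum_{k\in\mathbb Z}\big(c_k(z)-c_{k+1}(z)\big)C_k,\qquad P_z=\begin{pmatrix}D_z&\eta K_z\\0&D_z\end{pmatrix},$$
where $P_z$ acts on $Z\oplus_pZ$. We have
$$|c_k(z)-c_{k+1}(z)|\le|z|\int_{2^k}^{2^{k+1}}e^{-s\operatorname{Re}z}\,ds .$$
Hence $P_z$ is holomorphic and $\|P_z\|\le1+\eta H_p|z|/\operatorname{Re}z$.

The $(i,j)$ entry of $K_z$ is
$$\frac{c_j(z)-c_i(z)}{i-j}\,U_{i-j}\quad\text{for }i>j,\tag{8}$$
and it is zero otherwise. This gives $K_{z+w}=D_zK_w+K_zD_w$, so $(P_z)$ is a semigroup. It is strongly continuous at $0$: for finitely supported vectors, use (8), dominated convergence, and $(1/d)_{d\ge1}\in\ell^p$.

For $t>0$, all coefficients in the series for $K_t$ are positive. Thus $(P_t)$ is a positive semigroup, bounded analytic of angle $\pi/2$, with $\|P_t\|\le1+\eta H_p$. Keeping one term of the series gives
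$$K_t\ge\kappa C_k\quad\text{if }1\le2^kt\le2,\qquad\text{where }\kappa=e^{-2}-e^{-4}.\tag{9}$$

### Failure of $R$-sectoriality

Let $p\ne2$, let $Y=\ell^p(\mathbb Z)$, and let $V$ be the shift $Ve_j=e_{j+1}$. Take
$$U_d=V^l\quad\text{for }4^l\le d<4^{l+1}.$$
Choose $\eta$ with $\eta H_p\le\varepsilon$, and let $-A$ generate $e^{-t}P_t$. Then $\omega(A)=0$, and the norm bound of Theorem C holds.

Suppose that $A$ is $R$-sectorial. Then $\{2^k(2^k+A)^{-1}:k\ge0\}$ is $R$-bounded. By (9), the upper right corner of $2^k(2^k+A)^{-1}$ satisfies
$$\eta\,2^k\int_0^\infty e^{-(2^k+1)t}K_t\,dt\ge\eta\kappa e^{-4}C_k .$$
So $\{C_k:k\ge0\}$ satisfies (1) on positive vectors, with some constant $C$.

Fix positive $y_1,\dots,y_n\in Y$ and put $L=4^{n+1}$. For each $l=1,\dots,n$, split $\{0,\dots,L-1\}$ into consecutive blocks $B$ of length $4^{l+1}$. Let $B^-$ and $B^+$ be the first and last quarters of $B$, and set
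$$k_B=\max B^-,\qquad x_B=\mathbf 1_{B^-}\otimes y_l .$$
If $i\in B^+$ and $j\in B^-$, then $4^l<i-j<4^{l+1}$. Therefore
$$C_{k_B}x_B\ge\tfrac14\,\mathbf 1_{B^+}\otimes V^ly_l .$$

Apply (1) to all these pairs $(C_{k_B},x_B)$. The right side is at most $CL^{1/p}\|(\sum_l|y_l|^2)^{1/2}\|_Y$.

To estimate the left side, let $\Lambda_l$ be the union of the sets $B^+$ at level $l$, so that $|\Lambda_l|=L/4$. Put $v_i=(\mathbf 1_{\Lambda_l}(i)V^ly_l)_{l\le n}\in Y(\ell^2_n)$. By convexity, the left side is at least
$$\frac14\Big(\sum_{i=0}^{L-1}\|v_i\|^p\Big)^{1/p}\ge\frac{L^{1/p}}4\Big\|\frac1L\sum_{i=0}^{L-1}v_i\Big\|=\frac{L^{1/p}}{16}\Big\|\Big(\sum_l|V^ly_l|^2\Big)^{1/2}\Big\|_Y .$$
Consequently,
$$\Big\|\Big(\sum_l|V^ly_l|^2\Big)^{1/2}\Big\|_Y\le16C\,\Big\|\Big(\sum_l|y_l|^2\Big)^{1/2}\Big\|_Y .$$
Taking $y_l=e_0$ gives $n^{1/p}\le16Cn^{1/2}$. Taking $y_l=e_{-l}$ gives $n^{1/2}\le16Cn^{1/p}$. Since $p\ne2$, one of these fails for large $n$.

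This proves Theorem C on $Z\oplus_pZ=\ell^p$; its last sentence follows from (W) and (KW). For the function space, let the semigroup act pointwise on $L^p([0,1];\ell^p)$, which is lattice isometric to $L^p[0,1]$. ∎

## 7. Ergodic averages: proof of Theorem D

Use the construction of Section 6 with $Y=\mathbb C$ and $U_d=1$. Let $T=P_1$, acting on $\ell^p(\Gamma)$ with $\Gamma=\mathbb Z\sqcup\mathbb Z$. Then $T$ is positive and
$$M:=\sup_{n\ge0}\|T^n\|\le1+\eta H_p .$$
For $i>j$ we have $0\le c_j(n)-c_i(n)\le e^{-2^jn}$. So (8) gives
$$\sum_{n\ge0}\|T^ne_\gamma\|<\infty\qquad(\gamma\in\Gamma).\tag{10}$$

**Step 1: a large orbit.** For $\nu\ge1$, choose an integer $L_\nu$ with $\log L_\nu\ge8^\nu$. Put
$$y=\sum_{\nu\ge1}2^{-\nu}L_\nu^{-1/p}\,\mathbf 1_{\{-2L_\nu,\dots,-1\}}\in\ell^p(\mathbb Z).$$
Define $J:\ell^p(\Gamma)\to L^p[0,1]$ by
$$J(x,x')(s)=\sum_{\nu\ge1}2^{-\nu}L_\nu^{1/p}\,x_{-\lceil sL_\nu\rceil}\qquad(0<s\le1).$$
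The $\nu$th term is a positive finite-rank operator of norm $2^{-\nu}$. Hence $J$ is a positive compact contraction.

Fix $s$ and $\nu$. Put $i=-\lceil sL_\nu\rceil$ and $n_0=2^{1-i}$. For $n_0\le n\le2n_0$, inequality (9) with $k=i-1$ gives
$$(K_ny)_i\ge\kappa\sum_{d=1}^{L_\nu}\frac{y_{i-d}}d\ge\kappa\,2^{-\nu}L_\nu^{-1/p}\log L_\nu .$$
Therefore
$$\big(JT^n(0,y)\big)(s)\ge\eta\kappa2^\nu\qquad(n_0\le n\le2n_0).\tag{11}$$

**Step 2: an operator on $L^p[0,1]$.** Choose disjoint intervals $I_\gamma\subset[0,1]$, $\gamma\in\Gamma$, and define
$$\iota x=\sum_\gamma x_\gamma|I_\gamma|^{-1/p}\mathbf 1_{I_\gamma},\qquad(\Pi g)_\gamma=|I_\gamma|^{-1/p'}\int_{I_\gamma}g .$$
These are positive contractions, and $\Pi\iota=I$. Put $B=\Pi J$.

Since $J$ is compact, $\|\mathbf 1_EJ\|\to0$ as $|E|\to0$. By (10), we can choose the intervals so short that
$$\sum_{n\ge0}\|T^nB\|\le\sum_\gamma\|\mathbf 1_{I_\gamma}J\|\sum_{n\ge0}\|T^ne_\gamma\|\le1 .$$
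The identity
$$(T+\eta B)^n=T^n+\eta\sum_{j=0}^{n-1}T^{n-1-j}B\,(T+\eta B)^j$$
then gives $\|(T+\eta B)^n\|\le M/(1-\eta)$ by induction.

Define the positive operator $W=(\iota T+\eta J)\Pi$. Its powers are
$$W^{n+1}=(\iota T+\eta J)(T+\eta B)^n\,\Pi .$$
Thus $\sup_n\|W^n\|\le(M+\eta)M/(1-\eta)$, which is at most $1+\varepsilon$ if $\eta$ is small enough.

Finally, let $f=\iota(0,y)$. By positivity, $W^{n+1}f\ge\eta JT^n(0,y)$. For almost every $s$ and every $\nu$, inequality (11) now gives, with $n_0=n_0(s,\nu)$,
$$\frac1{2n_0}\sum_{n=1}^{2n_0}(W^nf)(s)\ge\tfrac12\eta^2\kappa\,2^\nu .$$
Letting $\nu\to\infty$ proves Theorem D. ∎
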